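# Most odd degree hyperelliptic curves have no unexpected points of degree up to g − O(log g)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Order the genus $g$ hyperelliptic curves over $\mathbb Q$ with a rational Weierstrass point by height. We prove that, as $g\to\infty$, a proportion tending to $1$ have no algebraic points of degree at most $g-(2+\varepsilon)\log_2 g$, apart from the point at infinity and points pulled back from $\mathbb P^1$. We also prove that in every genus a positive proportion have trivial Mordell–Weil group, and hence no such points of degree at most $2g$. Both results are unconditional.

## 1. Introduction

Let $\mathcal F_g$ be the set of separable polynomials
$$f=x^{2g+1}+a_2x^{2g-1}+\dots+a_{2g+1}\in\mathbb Z[x]$$
such that no prime $p$ satisfies $p^{2i}\mid a_i$ for all $i$. Order $\mathcal F_g$ by the height $\max|a_i|^{1/i}$. Let $C$ be the smooth projective curve $y^2=f(x)$, with point at infinity $\infty$ and Jacobian $J$. A closed point of $C$ is *expected* if it is $\infty$ or is the pullback, as a divisor, of a closed point of $\mathbb P^1$. Otherwise it is *unexpected*.

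### Previous results

* **Degree 1.** Poonen and Stoll [PS] proved that $C(\mathbb Q)=\{\infty\}$ for a positive proportion of curves when $g\ge3$, and for a proportion $1-O(g2^{-g})$. Romano and Thorne [RT] obtained a positive proportion for $g=2$.
* **Degree 2.** Laga and Swaminathan [LS] proved that for $g\ge4$ a proportion at least $2^{-4g^2-6g-7}$ have no unexpected points of degree at most $2$. They raise the problem of showing that the proportion tends to $1$, and note that this seems to need new ideas.
* **Degree $d<g$.** Gunther and Morrow [GM] proved, under an unproved tropical hypothesis, that a positive proportion have at most $B_d$ unexpected points of degree $d$, with $B_2=24$ and $B_3=114$.
* **Rank.** Bhargava and Gross [BG] bounded the average rank of $J(\mathbb Q)$ by $3/2$. Rank $0$ occurs with positive proportion for $g=1$ [BS]. We know of no such result for any $g\ge2$.

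### New results

**Theorem 1.** *Let $1\le d<g$. The curves in $\mathcal F_g$ that have an unexpected point of degree at most $d$ have upper density at most*
$$22\,(g+1)(d+4)(g-d)\,2^{d-g}.$$
*In particular, for each $\varepsilon>0$, the lower density of curves with no unexpected point of degree at most $g-(2+\varepsilon)\log_2g$ tends to $1$ as $g\to\infty$.*

**Theorem 2.** *Let $g\ge1$. For every $r\ge0$, the curves in $\mathcal F_g$ with $\dim_{\mathbb F_2}\mathrm{Sel}_2J=r$ have positive lower density. The curves with $J(\mathbb Q)=0$ have positive lower density, and they have no unexpected point of degree at most $2g$.*

Theorem 2 gives the conclusion of [GM] unconditionally, with every $B_d=0$ and in twice the range. Its bound $2g$ is optimal, because the roots of an irreducible $f$ give an unexpected point of degree $2g+1$.

The range in Theorem 1 should be optimal up to the logarithmic term. Any nonzero element of $J(\mathbb Q)$ produces an unexpected point of degree at most $g$, and half of these Jacobians are conjectured to have rank $1$. We do not prove density $1$ for a fixed genus, which is open even for $d=1$.

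Both theorems also hold for the family in [PS] and [LS], where an $x^{2g}$ term is allowed. For Theorem 1, use the form of Theorem 2.1 below given in [PS, §8]. Theorem 2 transfers by translating $x$.

### Method

Let $W\subset J$ be the locus of classes $[D-d\infty]$ with $D$ effective of degree $d$. Following the Selmer group Chabauty method of [PS] and [St], we show that few classes in $J(\mathbb Q_2)/2J(\mathbb Q_2)$ contain a point $Q$ with $2^kQ\in W$ for some $k$.

Earlier work does this by studying $2$-adic power series. We instead count obstructions to lifting sections of sheaves modulo $2^n$. This is an arithmetic version of the computation behind the Riemann–Kempf singularity theorem. It shows that $W(\mathbb Q_2)$ branches in at most $2^{d+1}$ ways at each $2$-adic level, however bad the reduction is. A mass formula controls the first level on average.

For Theorem 2 we use Selmer equidistribution in place of the Chebotarev theorem in the twisting method of Mazur–Rubin [MR] and Yu [Y]. The twisting prime can then be taken from a fixed finite set, so positive density is preserved.

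## 2. Results used

Put $N=2g+1$. For a prime $p$, the groups $J(\mathbb Q_p)/2J(\mathbb Q_p)$ form a finite covering space of the space of separable $f$ over $\mathbb Z_p$ [PS, §8].

**Theorem 2.1** (Bhargava–Gross [BG, Theorems 11.1 and 12.4]). *Let $F\subset\mathcal F_g$ be a nonempty family defined by fixing $f$ modulo an integer, and let $S$ be a finite set of primes. Suppose that for each $p\in S$ the corresponding $p$-adic ball consists of separable polynomials and trivializes the covering, with fibre $V_p$. Then for each $w\in\prod_{p\in S}V_p$, the average over $F$ of the number of nonzero $s\in\mathrm{Sel}_2J$ with image $w$ has limit superior at most $2/\prod_{p\in S}\#V_p$.*

We use only this upper bound; see [BSW2, §1] on the lower bound. Theorem 1 needs only $S=\{2\}$.

The equidistribution theorem is formulated in [BG] for one place, but its proof gives any finite $S$. That proof counts orbits with a product of local weights and bounds the average by
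$$2\prod_v\ \operatorname{avg}_{f}\frac{\#A_v(f)}{\#J(\mathbb Q_v)[2]}.$$
Here the averages are local, and $A_v(f)\subset J(\mathbb Q_v)/2J(\mathbb Q_v)$ is the locally constant set of classes allowed at $v$. When all classes are allowed, the factors are $|2|_v^{-g}$ and their product is $1$. Allowing one class at each $p\in S$ divides the factor at $p$ by $\#V_p$.

**Theorem 2.2** (Bhargava–Shankar–Wang). *The upper density of those $f\in\mathcal F_g$ with $p^2\mid\operatorname{disc}f$ for some prime $p>M$ tends to $0$ as $M\to\infty$.*

For all monic polynomials of height less than $X$, this follows from [BSW1, Theorem 1.5] for $p>X^{1/2}$, and from the local density $O(p^{-2})$ for smaller $p$. It passes to $\mathcal F_g$ because each $f$ of height less than $X$ has $\gg X$ translates $f(x+t)$ of height $O(X)$, all with the same discriminant.

**Theorem 2.3** (Yu [Y]). *Let $J'$ be a quadratic twist of $J$. Let $\alpha_v,\alpha'_v\subset H^1(\mathbb Q_v,J[2])$ be the local Kummer images of $J$ and $J'$. Then*
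$$\dim\mathrm{Sel}_2J-\dim\mathrm{Sel}_2J'\equiv\sum_v\dim\alpha_v/(\alpha_v\cap\alpha_v')\pmod 2.$$

Finally, a function on $C$ whose only pole is at $\infty$, of order at most $2g$, is a polynomial in $x$. Hence
$$\text{if }P\text{ is unexpected of degree }e\le 2g,\text{ then }[P-e\infty]\neq0. \tag{2.1}$$

## 3. The 2-adic Jacobian

In §§3–7 fix $1\le d<g$ and put $R=\mathbb Z_2$. Let $\mathcal U$ be the set of all monic $f\in R[x]$ of degree $N$ with nonzero discriminant. It carries the Haar probability measure $df$. Bars denote reduction modulo $2$.

For $f\in\mathcal U$, let $\mathcal C/R$ be the model with charts
$$\operatorname{Spec}A,\quad A=R[x,y]/(y^2-f),\qquad\text{and}\qquad w^2=z^{2g+2}f(1/z),\quad z=1/x.$$
Put $\mathcal C_n=\mathcal C\otimes\mathbb Z/2^n$. Since $N$ is odd, the special fibre $\mathcal C_1$ is geometrically integral. The surface $\mathcal C$ is normal, and it is smooth along $\infty$.

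Put $G=J(\mathbb Q_2)$. The divisor $\mathcal C_1$ is prime and principal. So every $L\in G$ extends to a reflexive sheaf $\widetilde L$ on $\mathcal C$, unique up to isomorphism. This sheaf is flat over $R$ and has depth $2$ at closed points. Its reduction $\overline L$ is therefore torsion-free of rank one on $\mathcal C_1$, with Euler characteristic $1-g$. Call any such sheaf on $\mathcal C_1$ a *degree zero sheaf*.

**Lemma 3.1.** *Each degree zero sheaf $\mathcal E$ has a type $j\in\{0,\dots,g\}$ with the following properties.*

1. *The $\mathbb F_2[x]$-module $M=\Gamma(\mathcal C_1\setminus\infty,\mathcal E)$ has a basis $e_1,e_2$ with pole orders $j$ and $N-j$ at $\infty$.*
2. *We have $h^0(\mathcal E(d\infty))\le d/2+1$, and this dimension is positive exactly when $j\le d$. Also $h^1(\mathcal E(2g\infty))=0$.*
3. *The sheaf $\mathcal E$ is determined by a pair $U,V\in\mathbb F_2[x]$ with $\deg V<\deg U=j$ and $U\mid\bar f-V^2$.*

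*Proof.* A nonzero section of $\mathcal E(n\infty)$ has cokernel of length $n$, so pole orders are nonnegative. Choose elements of $M$ of least even pole order $2u$ and least odd pole order $2v+1$. Since $x$ has pole order $2$, they form a basis. For large $n$ we have $h^0(\mathcal E(n\infty))=n+1-g$, which forces $u+v=g$. This proves (1). Counting pole orders gives (2).

Write $ye_1=Ve_1+Ue_2$. Comparing pole orders gives $\deg U=j$. After adding a multiple of $e_1$ to $e_2$, we may assume $\deg V<j$. The relation $y^2=\bar f$ then gives
$$ye_2=\frac{\bar f-V^2}{U}e_1-Ve_2.$$
So $U\mid\bar f-V^2$, and $(U,V)$ determines $M$. The Euler characteristic determines the extension across $\infty$. ∎

The curves $\mathcal C$ form a projective flat family with geometrically integral fibres over the space $\mathbb A^N_R$ of monic polynomials. Its relative $\operatorname{Pic}^0$ is a smooth separated group scheme $\mathcal P$ of finite type with connected fibres [BLR, §9.3]. Put
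$$H=\operatorname{Pic}^0(\mathcal C)=\mathcal P_f(R)\subset G,\qquad H_n=\ker\big(H\to\operatorname{Pic}\mathcal C_n\big)\quad(n\ge1).$$
These are open subgroups of the compact group $G$. For $1\le m\le n$, smoothness gives an isomorphism
$$\lambda_{n,m}:H_n/H_{n+m}\xrightarrow{\ \sim\ }H^1(\mathcal C_m,\mathcal O),$$
which sends a cocycle $1+2^na$ to $a$.

Let $\mu$ be the Haar measure on $G$ defined by the lattice $H^1(\mathcal C,\mathcal O)$ in its Lie algebra. Thus $\mu(H_1)=2^{-g}$. Let $t(f)$ be the number of monic divisors of $\bar f$ of degree at most $g$.

**Lemma 3.2.**

1. *$H/H_1\cong(\mathbb Z/2)^g$. In particular $\mu(H)=1$.*
2. *If $P\in H_n$, and either $n>m$ or $n=m=1$, then $\lambda_{n+1,m}(2P)=\lambda_{n,m}(P)$.*
3. *$H_1$ is torsion-free, and $2^kH_1=H_{k+1}$.*
4. *For $k\ge1$, the kernel of $2^k:H/H_1\to H_k/H_{k+1}$ has order at most $t(f)$.*

*Proof.* The map $\mathcal C_1\to\mathbb P^1$ is a homeomorphism, and squaring sends $\mathcal O_{\mathcal C_1}$ into $\mathcal O_{\mathbb P^1}$. So the square of a degree zero line bundle comes from $\mathbb P^1$ and is trivial. The same holds over $\overline{\mathbb F}_2$. The smooth connected $g$-dimensional group $\operatorname{Pic}^0_{\mathcal C_1}$ is thus killed by $2$. It is therefore unipotent and has $2^g$ rational points. This proves (1).

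For (2), use
$$(1+2^na)^2=1+2^{n+1}(a+2^{n-1}a^2).$$
If $n>m$, the last term vanishes modulo $2^m$. If $n=m=1$, the cocycle $a^2$ takes values in $\mathcal O_{\mathbb P^1}$, so it is a coboundary.

By (2), doubling gives isomorphisms $H_n/H_{n+1}\to H_{n+1}/H_{n+2}$ for all $n\ge1$. This proves (3), and shows that the kernel in (4) is the isomorphic image of $H[2]$.

Every element of $G[2]$ is the class of $D_u-(\deg u)\infty$, where $u\mid f$ is monic of degree at most $g$ and $D_u$ has ideal $(u,y)$. Since $D_u$ is flat over $R$, the reduction of this ideal is $(\bar u,y)$. So the image of $H[2]$ in $H/H_1$ has at most $t(f)$ elements. ∎

## 4. A mass formula

**Proposition 4.1.** *Fix a monic $f_0\in\mathbb F_2[x]$ of degree $N$, and a degree zero sheaf $\mathcal E$ on the corresponding curve. Then*
$$\int_{\bar f=f_0}\mu\{L\in G:\overline L\cong\mathcal E\}\,df\le 2^{-3g-1}.$$

*Proof.* **Step 1: Mumford coordinates.** Write the basis in Lemma 3.1(1) as $e,e'$, where $e$ has even pole order $2u$. Put $s_0=e+x^ue'$. It has pole order exactly $N$, and $s_0,e'$ is again a basis.

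Suppose $\overline L\cong\mathcal E$. By Lemma 3.1(2), the sections of $\widetilde L(N\infty)$ that restrict to a fixed generator along $\infty$ form an affine space $R^{g+1}$. Those reducing to $s_0$ form a subset of measure $2^{-g-1}$.

Such a section identifies $\widetilde L(N\infty)$ with $\mathcal O(D)$, where $D\subset\operatorname{Spec}A$ is an effective horizontal Weil divisor of degree $N$. The module $\mathcal O(D)/\mathcal O$ is free of rank $N$ over $R$. Its reduction $M/\bar As_0$ is cyclic over $\mathbb F_2[x]$. By Nakayama's lemma it is isomorphic to $R[x]/(U)$, with $U$ monic of degree $N$, and $y$ acts as a polynomial $V$ of degree less than $N$.

The annihilator of this module is the ideal of $D$, which is therefore $I=(U,y-V)$. The pair $(U,V)$ determines $D$. It also determines $f$, as the unique monic polynomial of degree $N$ congruent to $V^2$ modulo $U$. Moreover $(\bar U,\bar V)$ depends only on $(\mathcal E,s_0)$.

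So the pairs $(f,D)$ obtained in this way inject into one residue class of pairs $(U,V)\in R^{2N}$. That class has measure $2^{-2N}$.

An element $(a+by)/U$, with $a,b\in R[x]$, lies in $I^{-1}$ exactly when $a\equiv bV\pmod U$. Thus $I^{-1}=R[x]\oplus R[x](y+V)/U$. It follows that every pair in the residue class gives a sheaf with reduction $\mathcal E$, so the set being integrated is measurable. It also follows that $\mathcal O(D)/\mathcal O$ has $R$-basis
$$\phi_r=x^r(y+V)/U,\qquad 0\le r<N.$$

**Step 2: change of variables.** Discard a null set, so that $D=\sum_i(x_i,y_i)$ with the $x_i$ distinct and all $y_i\ne0$. Let $\Delta$ be the Vandermonde determinant of the $x_i$. Write $dU,dV,df,d\mathbf x,d\mathbf y$ for the coordinate volume forms. The relations $U=\prod(x-x_i)$, $V(x_i)=y_i$ and $f(x_i)=y_i^2$ give, up to sign,
$$dU=\Delta\,d\mathbf x,\qquad \Delta\,d\mathbf x\wedge dV=d\mathbf x\wedge d\mathbf y,\qquad \Delta\,d\mathbf x\wedge df=\Big(\prod_i2y_i\Big)d\mathbf x\wedge d\mathbf y.$$
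Hence $dU\wedge dV=\pm\,\Omega\wedge df$, where $\Omega=\Delta\,d\mathbf x/\prod_i2y_i$ is a top-degree form on $\operatorname{Sym}^NC$.

The tangent space of $\operatorname{Sym}^NC$ at $D$ is $H^0(\mathcal O(D)/\mathcal O)\otimes\mathbb Q_2$. The vector $\phi_r$ moves $x_i$ with velocity $-2y_ix_i^r/U'(x_i)$. Therefore
$$\Omega(\phi_0,\dots,\phi_{N-1})=\pm\Delta^2\Big/\prod_iU'(x_i)=\pm1.$$
So $|\Omega|$ is the measure defined by the lattice $H^0(\mathcal O(D)/\mathcal O)$.

**Step 3: integration along the Abel–Jacobi map.** Lemma 3.1(2) gives $H^1(\mathcal C,\mathcal O(D-\infty))=0$. Also $H^1(\mathcal C,\mathcal O(-\infty))=H^1(\mathcal C,\mathcal O)$. We obtain an exact sequence of lattices
$$0\to H^0(\mathcal C,\mathcal O(D-\infty))\to H^0(\mathcal O(D)/\mathcal O)\to H^1(\mathcal C,\mathcal O)\to0.$$
After inverting $2$, this is the tangent sequence of the Abel–Jacobi map. The left lattice defines the probability measure on the affine space of sections in Step 1. The right lattice defines $\mu$.

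By Fubini's theorem, $2^{-g-1}$ times the integral in the proposition is at most $2^{-2N}=2^{-4g-2}$. ∎

For $n\ge1$ define
$$W^{[n]}=\{L\in G:\ \widetilde L(d\infty)|_{\mathcal C_n}\text{ has a section that is nonzero modulo }2\}.$$
This is a union of cosets of $H_n$. It contains $W(\mathbb Q_2)$, because a nonzero section over $\mathbb Q_2$ can be scaled to be integral and nonzero modulo $2$.

**Corollary 4.2.** *We have*
$$\int_{\mathcal U}\mu(W^{[1]})\,df\le2^{d+1-g},\qquad \int_{\mathcal U}t(f)\,\mu(G)\,df\le\tfrac{16}3(g+1).$$

*Proof.* By Lemma 3.1(3), there are at most $2^j\cdot2^j\cdot2^{N-j}$ pairs $(f_0,\mathcal E)$ of type $j$. By Proposition 4.1 their total mass is at most $2^{j-g}$. Summing over $j\le d$ gives the first bound.

For the second, fix $i,j\le g$. We count quadruples $(U,V,f_1,f_2)$ over $\mathbb F_2$ with
$$\deg V<\deg U=j,\quad\deg f_1=i,\quad\deg f_2=N-i,\quad f_1f_2\equiv V^2\pmod U.$$
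Put $a=\gcd(U,f_1)$ and write $a=a_1a_2^2$ with $a_1$ squarefree. Then $a\mid V^2$, so $a_1a_2\mid V$. Write $|a|=2^{\deg a}$. For given $a$, the numbers of choices of $U,f_1,V,f_2$, in that order, are at most
$$2^j/|a|,\qquad 2^i/|a|,\qquad 2^j/|a_1a_2|,\qquad 2^{N-i-j}|a|.$$
The total is at most
$$2^{N+j}\sum_{a_1,a_2}|a_1|^{-2}|a_2|^{-3}\le2^{N+j}\cdot2\cdot\tfrac43.$$
Multiply by $2^{-3g-1}$ and sum over $i$ and $j$. ∎

## 5. Lifting sections

**Proposition 5.1.** *Let $f\in\mathcal U$ and $L\in G$.*

1. *For every $n\ge1$, the set $(L+H_n)\cap W^{[n+1]}$ consists of at most $2^{d+1}$ cosets of $H_{n+1}$.*
2. *Fix $m\ge1$. As $k\ge2m$ varies, there are at most $1+m(d+2)$ distinct sets*
$$\{Q\in G:\ 2^mQ\in H_1,\ \ L+2^kQ\in W^{[k+1]}\}.$$
*If $L=0$, these sets are all equal.*

*Proof.* Put $\mathcal L=\widetilde L(d\infty)$ and $h=h^0(\mathcal C_1,\mathcal L)$. By Lemma 3.1, $h\le d/2+1$.

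For $n\ge m\ge1$, let $\beta:H^0(\mathcal C_n,\mathcal L)\to H^1(\mathcal C_m,\mathcal L)$ be the connecting map of
$$0\to\mathcal L/2^m\xrightarrow{2^n}\mathcal L/2^{n+m}\to\mathcal L/2^n\to0.$$
Define
$$Z_{n,m}=\{(s\bmod2^m,\ \beta s):s\in H^0(\mathcal C_n,\mathcal L)\}\subset H^0(\mathcal C_m,\mathcal L)\times H^1(\mathcal C_m,\mathcal L).$$

Let $P\in H_n$. On the two affine charts of $\mathcal C_{n+m}$, it is given by a gluing function $1+2^na$. A section of $\mathcal L\otimes\widetilde P$ on $\mathcal C_{n+m}$ is then a pair $(s',s'')$ of local sections of $\mathcal L$ with $s'-s''=2^nas''$. Consequently
$$L+P\in W^{[n+m]}\iff\lambda_{n,m}(P)\cup s=b\ \text{ for some }(s,b)\in Z_{n,m}\text{ with }\bar s\ne0. \tag{5.1}$$

We now compute $Z_{n,m}$. Since $\mathcal L$ is flat over $R$, a two-term complex of finite free $R$-modules computes its cohomology compatibly with base change. By Smith normal form, we may take this complex to be a direct sum of pieces of three kinds:

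* A copy of $R$ in degree $0$. It contributes to $Z_{n,m}$ the cyclic group generated by $(1,0)$.
* A complex $[R\xrightarrow{2^e}R]$ with $e\ge1$. It contributes the cyclic group generated by $\big(2^{\max(n-e,0)},\,2^{\max(e-n,0)}\big)$ modulo $2^m$.
* A copy of $R$ in degree $1$. It contributes nothing.

The first two kinds together account for exactly $h$ pieces.

To prove (1), take $m=1$. Each listed generator is nonzero, so $\#Z_{n,1}=2^h$. Since $\mathcal C_1$ is integral, a nonzero section $s$ gives an injection $\mathcal O_{\mathcal C_1}\to\mathcal L/2$ whose cokernel has finite support. So
$$\cup\,s:H^1(\mathcal C_1,\mathcal O)\to H^1(\mathcal C_1,\mathcal L)$$
is surjective. Its source has dimension $g$, and its target has dimension $h-(d+1-g)$. Its fibres therefore have $2^{d+1-h}$ elements. By (5.1), at most $2^h\cdot2^{d+1-h}$ values of $\lambda_{n,1}(P)$ occur.

To prove (2), put $n=k-m+1>m$. If $2^mQ\in H_1$, then Lemma 3.2 shows that $2^kQ\in H_n$ and that $\lambda_{n,m}(2^kQ)$ is independent of $k$. By (5.1), the set in (2) depends on $k$ only through $Z_{n,m}$.

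The description above gives $Z_{n+1,m}=Z_{n,m}$ unless $e-m\le n<e+m$ for one of the at most $h$ exponents $e$. So at most $1+2mh\le1+m(d+2)$ sets occur.

If $L=0$, then $h^0(\mathcal O(d\infty))=\lfloor d/2\rfloor+1$ on both fibres of $\mathcal C$. There are then no pieces of the second kind, and $Z_{n,m}$ is independent of $n$. ∎

## 6. The exceptional classes

Write $G=G'\times T$, where $G'$ is pro-$2$ and $T$ is finite of odd order. Then $H\subset G'$. Define $m\ge1$ by $[G':H]=2^{m-1}$. Thus
$$2^mG'\subset H_1,\qquad\mu(G)=2^{m-1}\#T.$$
For $\tau\in T$ and $k\ge0$, put
$$B(\tau,k)=\{Q\in G':\tau+2^kQ\in W^{[k+1]}\}.$$
Let $B$ be the union of all these sets. Let $\Sigma_f$ be the image of $B$ in $G/2G$, and put $\sigma(f)=\#\Sigma_f/\#(G/2G)$. Decomposing $Q$ in $G'\times T$ shows that
$$\text{if }Q\in G\text{ and }2^kQ\in W\text{ for some }k\ge0,\text{ then }(Q\bmod2G)\in\Sigma_f. \tag{6.1}$$

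**Proposition 6.1.** *We have*
$$\int_{\mathcal U}\sigma(f)\,df\le2^{d+1-g}\Big(1+\tfrac{16}3(g+1)(d+4)(g-d)\Big).$$

*Proof.* Since $2^kH_1=H_{k+1}$, the set $B$ is a union of cosets of $H_1$. There are $2^g\mu(B)$ of them. The finite group $G'/H_1$ contains $(\mathbb Z/2)^g$, so $[G':2G'+H_1]\ge2^g$. Each coset of $H_1$ therefore covers a fraction at most $2^{-g}$ of $G/2G=G'/2G'$. Hence $\sigma(f)\le\mu(B)$.

For $k=0$ we have $\sum_\tau\mu(B(\tau,0))=\mu(W^{[1]})$.

Let $k\ge1$. The map $Q\mapsto\tau+2^kQ$ sends each coset of $H$ into one coset of $H_k$. By Proposition 5.1(1) and Lemma 3.2(4), each coset of $H$ contains at most $2^{d+1}t(f)$ cosets of $H_1$ lying in $B(\tau,k)$. Thus
$$\mu(B(\tau,k))\le2^{m-1}\,t(f)\,2^{d+1-g}.$$
By Proposition 5.1(2), for fixed $\tau$ there are at most $(2m-1)+1+m(d+2)=m(d+4)$ distinct sets $B(\tau,k)$ with $k\ge1$. Summing over these sets and over $\tau$ gives
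$$\sigma(f)\le\mu(W^{[1]})+m(d+4)\,t(f)\,\mu(G)\,2^{d+1-g}.$$

This inequality remains true with $m$ replaced by $g-d$. Indeed, if $m>g-d$ then $\mu(G)\ge2^{g-d}$, so the new right side exceeds $1\ge\sigma(f)$. Now apply Corollary 4.2. ∎

The integral polynomials form a null set in $\mathcal U$. We must therefore show that (6.1) survives taking limits in $f$. This needs control of torsion. The next lemma adapts the monodromy argument of [PS, §§7–8].

**Lemma 6.2.**

1. *For almost every $f\in\mathcal U$, the variety $W$ contains no nonzero point of odd order.*
2. *For every $g\ge1$, the group $J(\mathbb Q)$ is torsion-free for a set of $f\in\mathcal F_g$ of density $1$.*

*Proof.* By A'Campo [A], the geometric monodromy group of the family contains the level $2$ congruence subgroup of $\mathrm{Sp}_{2g}(\mathbb Z)$. For odd $n>1$ it is therefore transitive on points of exact order $n$. These points thus form an irreducible finite étale cover of the parameter space.

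For (1), it suffices to find, for each such $n$, one complex hyperelliptic Jacobian with a point of order $n$ outside $W$. The exceptional $f$ then lie in a countable union of proper subvarieties.

The variety $W$ lies in the symmetric theta divisor $\{L:h^0(L((g-1)\infty))>0\}$. On a product of $g$ elliptic curves, the symmetric theta divisors have the form $\bigcup_i\{z_i=t_i\}$ with $2t_i=0$. A point whose coordinates all have order $n$ lies on none of them. The existence of such a point is an open condition on a principally polarized abelian variety. The product is the Jacobian of a chain of elliptic curves glued at $2$-torsion points, and this chain is a limit of smooth hyperelliptic curves. This proves (1).

For (2), note that $H_1$ is torsion-free, so $\#J(\mathbb Q)_{\rm tors}\le2^g\mu(G)$. This bound is continuous on $\mathcal U$. It is therefore bounded outside a set of $f$ of arbitrarily small density. So it suffices to exclude points of a fixed prime order $\ell$.

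Monodromy fixes no nonzero point of $J[\ell]$. For $\ell=2$ this holds because it permutes the $N$ roots through the full symmetric group. Hilbert's irreducibility theorem now shows that $J(\mathbb Q)[\ell]\neq0$ has density $0$. ∎

Let $\mathcal G\to\mathcal U$ be the proper family of $2$-adic manifolds with fibres $G$. Let $\mathcal V\to\mathcal U$ be the finite covering with fibres $G/2G$. Let $\mathcal K\subset\mathcal V$ be the closure of the image of
$$\{(f,Q)\in\mathcal G:\ 2^kQ\in W\text{ for some }k\ge0\}.$$

**Proposition 6.3.** *For almost every $f\in\mathcal U$, the fibre $\mathcal K_f$ is contained in $\Sigma_f$.*

*Proof.* Let $f$ satisfy Lemma 6.2(1). By properness, any element of $\mathcal K_f$ is the class of some $Q$ with $(f,Q)=\lim(f_i,Q_i)$ and $2^{k_i}Q_i\in W$. If $(k_i)$ has a bounded subsequence, then $2^kQ\in W$ for some $k$, and (6.1) applies. So we may assume that $k_i\to\infty$ and that $2^{k_i}Q_i$ converges to a point $P\in W$.

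The set $\mathcal P(R)$ is compact and open in $\mathcal P(\mathbb Q_2)$. So membership in $H_1$ is an open and closed condition on $\mathcal G$.

Let $m$ and $r=\#T$ be the invariants of the limit $f$. Since $r2^mQ\in H_1$, we have $r2^mQ_i\in H_1$ for large $i$. Hence $r2^{k_i}Q_i\in H_{k_i-m+1}$, and in the limit $rP=0$. By the choice of $f$, this forces $P=0$.

Thus $2^{k_i}Q_i\in H_1$ for large $i$. Since $r$ is odd, it follows that $2^mQ_i\in H_1$. Hence $2^mQ\in H_1$, and so $Q\in G'$.

Apply Proposition 5.1(2) to $f_i$, with $L=0$. From $2^{k_i}Q_i\in W^{[k_i+1]}$ we get $2^{2m}Q_i\in W^{[2m+1]}$. This condition depends only on the image of $(f_i,2^{2m}Q_i)$ in $\mathcal P(\mathbb Z/2^{2m+1})$, so it passes to the limit. Hence $Q\in B(0,2m)$. ∎

## 7. Proof of Theorem 1

By Lemma 6.2(2), we may assume that $J(\mathbb Q)$ is torsion-free. Suppose $C$ has an unexpected point $P$ of degree $e\le d$. By (2.1), the class $[P-e\infty]$ is a nonzero element of $W(\mathbb Q)$. Write it as $2^kQ$ with $Q\in J(\mathbb Q)\setminus2J(\mathbb Q)$. Then $Q$ gives a nonzero element of $\mathrm{Sel}_2J$ whose image at $2$ lies in $\mathcal K$.

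Let $\mathcal U^0\subset\mathcal U$ consist of the polynomials that have no $x^{2g}$ term and are minimal at $2$. The family $\mathcal F_g$ is equidistributed in $\mathcal U^0$.

Since $N$ is a $2$-adic unit, translation of $x$ identifies $\mathcal U$ with the product of $R$ and the polynomials having no $x^{2g}$ term. This identification preserves measure, and translation does not change $(\mathcal C,\infty)$. The non-minimal polynomials have relative measure at most $2^{-10}$. By Proposition 6.3, the average of $\#\mathcal K_f/\#(G/2G)$ over $\mathcal U^0$ is therefore at most
$$\eta=(1-2^{-10})^{-1}\int_{\mathcal U}\sigma(f)\,df.$$

Fix $\varepsilon>0$, and choose a compact open subset of $\mathcal U^0$ of relative measure at least $1-\varepsilon$. The part of $\mathcal K$ above it is compact. So it is covered by finitely many sets of the form (ball) × (one class), of total measure at most $\eta+\varepsilon$, where each fibre of $\mathcal V$ has mass $1$.

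Apply Theorem 2.1 with $S=\{2\}$ to each of these sets. The curves with an unexpected point of degree at most $d$ then have upper density at most $\varepsilon+2(\eta+\varepsilon)$.

Let $\varepsilon\to0$, and put $Y=(g+1)(d+4)(g-d)\ge15$. Proposition 6.1 gives
$$2\eta\le(1-2^{-10})^{-1}\Big(4+\tfrac{64}3Y\Big)2^{d-g}\le22\,Y\,2^{d-g}.\qquad∎$$

## 8. Proof of Theorem 2

Write $\rho(f)=\dim\mathrm{Sel}_2J$. Call an odd prime $q$ *suitable* for $f\in\mathcal F_g$ if $f\bmod q$ is a linear polynomial times an irreducible polynomial of degree $2g$. In that case $J(\mathbb Q_q)/2J(\mathbb Q_q)\cong\mathbb F_2$. Write $s_q\in\mathbb F_2$ for the image of $s\in\mathrm{Sel}_2J$.

For suitable $q$, put $f^q=q^Nf(x/q)$. This polynomial defines the quadratic twist by $q$. Its height is $q$ times that of $f$. It lies in $\mathcal F_g$, because $q$ does not divide every $a_i$.

**Lemma 8.1.** *Let $M\ge2$, and suppose that $p^2\nmid\operatorname{disc}f$ for all primes $p>M$. Let $q\equiv1\pmod{8\prod_{p\le M}p}$ be suitable for $f$. If $s_q=0$ for all $s\in\mathrm{Sel}_2J$, then $\rho(f^q)=\rho(f)+1$. Otherwise $\rho(f^q)=\rho(f)-1$.*

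*Proof.* We compare the local conditions $\alpha_v$ and $\alpha_v'$ of $f$ and $f^q$. They agree at $\infty$ and at every $p\le M$, since $q$ is a square there.

Let $p>M$ with $p\ne q$. Both discriminants have valuation at most $1$ at $p$. So both Weierstrass models are regular with geometrically integral special fibre, and both Néron models have connected special fibre. Both local conditions therefore equal the unramified subgroup.

At $q$, both conditions are lines. They are distinct, because $J$ has good reduction and the twist is ramified [Y, §2].

Let $S_0$ be the group of global classes that vanish at $q$ and satisfy the common conditions elsewhere. It has codimension at most $1$ in each of the two Selmer groups. By Theorem 2.3, their dimensions have opposite parity. So exactly one of them equals $S_0$, which proves the lemma. ∎

**Proposition 8.2.** *Given $r\ge0$ and $\varepsilon>0$, there is a finite set $S$ of primes with the following property. Outside a set of upper density less than $\varepsilon$, every $f$ with $\rho(f)=r$ has a suitable $q\in S$ with $\rho(f^q)=r+1$. If $r\ge1$, it also has a suitable $q\in S$ with $\rho(f^q)=r-1$.*

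*Proof.* By Theorem 2.2, choose $M$ so that the discriminant hypothesis of Lemma 8.1 fails on a set of upper density less than $\varepsilon/2$. Let $S$ consist of $K$ primes congruent to $1$ modulo $8\prod_{p\le M}p$, where $K$ will be large. Let $S(f)\subset S$ be the set of those suitable for $f$.

There are at least $q^{2g}/(4g)$ monic irreducible polynomials of degree $2g$ over $\mathbb F_q$. So each $q\in S$ is suitable with probability at least $1/(4g)$. These events are independent, by the Chinese remainder theorem. Chebyshev's inequality gives
$$\#S(f)\ge K/(8g) \tag{8.1}$$
outside a set of density $O_g(1/K)$.

For $s\in\mathrm{Sel}_2J$, put
$$E(f,s)=\sum_{q\in S(f)}(-1)^{s_q}.$$
On each residue class of $f$ modulo $\prod_{q\in S}q$, the set $S(f)$ is constant. Apply Theorem 2.1 on that class with this set of primes. A sum of $n$ independent uniform signs has mean square $n$. So the average of $\sum_{s\ne0}E(f,s)^2$ has limit superior at most $2K$. Hence
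$$|E(f,s)|\le K^{2/3}\quad\text{for all }s\ne0 \tag{8.2}$$
outside a set of upper density at most $2K^{-1/3}$.

Suppose that $\rho(f)=r$ and that (8.1) and (8.2) hold. By orthogonality of characters, the number of $q\in S(f)$ at which the whole Selmer group vanishes is
$$2^{-r}\sum_sE(f,s)=2^{-r}\#S(f)+\theta K^{2/3},\qquad|\theta|\le1.$$
For $K$ large in terms of $g$ and $r$, this number is positive. If $r\ge1$, it is also less than $\#S(f)$. Enlarge $K$ until the last two exceptional sets have total upper density less than $\varepsilon/2$, and apply Lemma 8.1. ∎

We can now finish the proof. Let $n(X)$ count the $f\in\mathcal F_g$ of height less than $X$, and let $n_r(X)$ count those with $\rho(f)=r$. The function $n(X)$ is asymptotic to a constant times a power of $X$.

Fix $r$ and $\delta>0$. Take $S$ from Proposition 8.2 with $\varepsilon=\delta/2$, and put $c=\max S$. Each map $f\mapsto f^q$ is injective. So for all large $X$, and for $r'=r\pm1$ with $r'\ge0$,
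$$n_r(X)\ge\delta\,n(X)\quad\Longrightarrow\quad n_{r'}(cX)\ge\frac{\delta\,n(X)}{2\,\#S}\ge\delta'\,n(cX), \tag{8.3}$$
where $\delta'>0$ does not depend on $X$.

Theorem 2.1 with $S=\varnothing$ shows that the curves with $\rho(f)\ge2$ have upper density at most $2/3$. So for every large $X$, at least one of $n_0(X)$ and $n_1(X)$ is at least $n(X)/7$.

Given $r$, start from that one and apply (8.3) at most $r+1$ times. We obtain constants $c_r,\delta_r>0$ such that $n_r(c_rX)\ge\delta_r\,n(c_rX)$ for all large $X$. Thus the curves with $\rho(f)=r$ have positive lower density.

If $\rho(f)=0$, then $J(\mathbb Q)$ is finite. By Lemma 6.2(2), it is trivial outside a set of density $0$. Finally, if $J(\mathbb Q)=0$, then (2.1) excludes unexpected points of degree at most $2g$. ∎
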